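# Asymptotic stability of chiral Bloch walls in the energy space, without symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the conservative Landau–Lifshitz equation on the line with easy-axis anisotropy and a Dzyaloshinskii–Moriya term of strength $\varepsilon$. Ibrahim, Melcher and Shimizu proved a time-integrated local decay estimate for symmetric $H^2$ perturbations of the Bloch wall when $\varepsilon>0$. We prove that every small $H^1$ perturbation converges locally, as $t\to\infty$, to a travelling wall. This holds for all $\varepsilon>0$. It also holds for all but finitely many $\varepsilon\in[-\frac14,0)$, where the wall is not a local energy minimizer and has an internal mode. We also prove global well-posedness in the energy space, and orbital stability for all $\varepsilon$ above the known instability threshold.

## 1. Introduction

We study maps $m:\mathbb R_t\times\mathbb R_x\to\mathbb S^2$ solving
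$$m_t=m\times(m''-2\varepsilon e_1\times m'+m_3e_3)=m\times m''+2\varepsilon m_1m'+m_3\,m\times e_3=:N(m).\tag{1}$$
Put $b=\operatorname{sech}x$ and $p=\tanh x$. The Bloch wall $Q_0=(0,b,p)$ is stationary for every $\varepsilon$. The energy space and the energy are
$$\mathcal E=\{m:\mathbb R\to\mathbb S^2:\ m-Q_0\in H^1\},\qquad E(m)=\int\tfrac12|m'|^2-2\varepsilon m_2m_3'+\tfrac12(1-m_3^2).$$
Define
$$L_\varepsilon=-\partial_x^2+1-2b^2+2\varepsilon b,\qquad \varepsilon_*=\inf\{\varepsilon:\ L_\varepsilon\ge0\text{ on }b^\perp\}.$$
Recall that $L_0b=0$ and $L_0\ge1$ on $b^\perp$. Hence $\varepsilon_*\le-\frac12$. Numerically, $\varepsilon_*\approx-1.3$ [IMS].

### Previous results

The best known results for (1) are due to Ibrahim, Melcher and Shimizu [IMS], who work with $m-Q_0\in H^2$. Call $m$ *symmetric* if $m_1,m_3$ are odd and $m_2$ is even. They prove the following.

- The equation is locally well-posed, with an $H^1$ continuation criterion.
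- $Q_0$ is orbitally stable for $\varepsilon>0$ and unstable for $\varepsilon<\varepsilon_*$. For $\varepsilon_*<\varepsilon\le0$ it is stable under symmetric perturbations, and the general case is left open.
- For $\varepsilon>0$ and small symmetric perturbations, a local $H^1$ norm of $m(t)-Q_0$ is square integrable in time. This gives convergence along a sequence of times.

Travelling walls for small $\varepsilon>0$ were constructed in [KMV]. Li, Wang and Zhao [LWZ] proved asymptotic stability, for smooth weighted perturbations, in an integrable nanowire model that is equivalent to $\varepsilon=0$. The damped nanowire model is treated in [CI].

### New results

**Theorem 1 (asymptotic stability).** *There is a finite set $\Sigma\subset[-\frac14,0)$ such that the following holds for every $\varepsilon\in[-\frac14,\infty)\setminus(\Sigma\cup\{0\})$.*

*Equation (1) has a smooth family of travelling walls $Q_c(x-ct)$, $|c|\ll1$, passing through $Q_0$. For every $\gamma>0$ there are $\delta_0,C>0$ with the following property. If $m(0)\in\mathcal E$ and $\delta:=\|m(0)-Q_0\|_{H^1}\le\delta_0$, then there are $C^1$ functions $y(t),c(t)$ and a number $c_+$ such that:*

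*(a) As $t\to\infty$, we have $c(t)\to c_+$, $\dot y(t)\to c_+$, and*
$$m(t,\cdot+y(t))-Q_{c_+}\to0\quad\text{weakly in }H^1\text{ and uniformly on compact sets.}$$

*(b) With $n=2$ if $\varepsilon>0$ and $n=4$ if $\varepsilon<0$,*
$$\int_0^\infty\big\|e^{-\gamma|x|}\big(m(t,\cdot+y(t))-Q_{c(t)}\big)\big\|_{H^1}^n\,dt\le C\delta^2.$$

*(c) The number $M=\langle L_\varepsilon^{-1}b,b\rangle$ is nonzero, and $\big|c_++M^{-1}\int b\,m_1(0)\,dx\big|\le C\delta^2$.*

By (c), the limiting wall moves in general, so the symmetry assumption cannot be removed without allowing a nonzero speed. For symmetric data and $\varepsilon>0$ we get $y\equiv c\equiv0$, so (b) contains the main theorem of [IMS].

**Theorem 2 (orbital stability).** *Let $\varepsilon>\varepsilon_*$ and $d(m)=\inf_y\|m(\cdot+y)-Q_0\|_{H^1}$. If $m(0)\in\mathcal E$ and $d(m(0))$ is small, then $d(m(t))\le C\,d(m(0))$ for all $t$.*

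Together with the instability result of [IMS], this settles orbital stability for every $\varepsilon\ne\varepsilon_*$.

**Theorem 3 (well-posedness).** *For every $\varepsilon\in\mathbb R$ and $m(0)\in\mathcal E$, equation (1) has a unique solution $m\in C(\mathbb R;\mathcal E)$ with $m'\in L^4_{\rm loc}(\mathbb R;L^\infty)$. It conserves $E$ and depends continuously on $m(0)$, locally uniformly in time.*

We do not prove asymptotic stability for $\varepsilon=0$ or for $\varepsilon_*<\varepsilon<-\frac14$, and we do not decide whether $\Sigma$ is empty.

### Method

We follow the scheme of two virial estimates and a regularized transformed problem, due to Kowalczyk, Martel and Muñoz [KMM1, KMM2] and adapted to Schrödinger equations by Martel [M1, M2]. The internal mode is treated by a Fermi golden rule [SW], using an approximate profile and a functional of the kind used in [CM, M2]. The first term of our large-scale virial is the weighted momentum of [IMS].

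Three ingredients are specific to this problem.

1. A moving wall destroys the positivity of the momentum virial. Equation (1) has neither a Galilean symmetry nor a conserved mass to repair this. We add a mass correction whose weight *decays* at infinity (Lemma 6).
2. One Darboux transformation gives an explicit fourth-order operator with a positive commutator, for both signs of $\varepsilon$ (Lemma 4).
3. The golden rule constant is computed explicitly to first order in $\varepsilon$ (Lemma 3).

**Notation.** We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the $L^2$ norm and pairing, $\partial=\partial_x$, and $\langle x\rangle=(1+x^2)^{1/2}$. A map is *smooth* if $m-Q_0\in H^k$ for all $k$. Constants may depend on $\varepsilon$, except in the estimates of Lemma 2 and the expansions in Lemma 3. Cauchy–Schwarz and $\int_0^\infty xb^2=\log2$ give
$$\int b^2|f-f(0)|^2\le(\log2)\|f'\|^2.\tag{2}$$

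## 2. Proof of Theorem 3

We quote two facts.

(i) For an integer $k\ge2$ and $m(0)-Q_0\in H^k$, there is a unique local solution with $m-Q_0\in C_tH^k$. It continues as long as this norm stays bounded. This is the classical energy method; see [IMS, Proposition D.1] and [S].

(ii) Let $W(t,x)$ be real and locally bounded, with $|\partial^kW|\le C_k$ for all $k\ge2$. Then the propagator of $\psi_t=i\psi''-iW\psi$ is unitary on $L^2$ and satisfies $\|U(t,s)\|_{L^1\to L^\infty}\le C|t-s|^{-1/2}$ for $|t-s|\le T_0$. Here $C$ and $T_0$ depend only on the $C_k$. Consequently the $L^4_tL^\infty_x$ Strichartz estimate holds on intervals of length $T_0$. See [F] and [C, §2.1].

**Step 1: the $H^1$ bound.** Smooth solutions conserve $E$, so $\|m'\|^2\lesssim1+|E|+\|m-Q_0\|^2$. Since $m\times m''=(m\times m')'$, we have $\|m_t\|_{H^{-1}}\lesssim1+\|m-Q_0\|_{H^1}$. Gronwall's lemma for $\|m-Q_0\|^2$ therefore bounds $\|m-Q_0\|_{H^1}$ on bounded time intervals.

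**Step 2: the Strichartz bound.** As in [CSU], take a unit tangent field $\mathbf e$ along a smooth solution, parallel in $x$. The frame $(\mathbf e,m\times\mathbf e)$ identifies tangent vectors with complex numbers. Let $q$ and $n$ represent $m'$ and $e_3-m_3m$. Then $n'=-m_3q$, and $m_t$ is represented by $h=iq'+2\varepsilon m_1q+im_3n$. With $a=\mathbf e_t\cdot(m\times\mathbf e)$, the compatibility conditions are
$$q_t+iaq=h',\qquad a'=-\operatorname{Im}(\bar qh)=-\tfrac12(|q|^2+m_3^2)'.$$
After rotating the frame by a time-dependent angle,
$$q_t=iq''+2\varepsilon(m_1q)'+i(m_3n)'+\tfrac i2(|q|^2+m_3^2)q.\tag{3}$$

Set $\psi=e^{-i\vartheta}q$ with $\vartheta=\varepsilon\int_0^xm_1+\vartheta_0(t)$. For suitable $\vartheta_0$, the first component of (1) gives
$$\vartheta_t=\varepsilon(m\times m')_1+\varepsilon^2m_1^2+\varepsilon\int_0^xm_2m_3.$$
The last term is $|\varepsilon|$-Lipschitz in $x$. It thus differs by $O(1)$ from its unit-scale mollification $W$, which satisfies (ii) with constants independent of $m$. The terms containing $\psi'$ cancel, and
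$$\psi_t=i\psi''-iW\psi+O(|\psi|+|\psi|^3).$$
On an interval $I$ with $|I|\le T_0$ and $\sup_I\|m'\|\le\ell$, we obtain
$$\|\psi\|_{L^4_IL^\infty}\lesssim\ell\big(1+|I|^{1/2}\|\psi\|_{L^4_IL^\infty}^2\big).$$
By continuity, $\|m'\|_{L^4_IL^\infty}\lesssim\ell$ when $|I|\ll(1+\ell)^{-4}$.

Now differentiate (3) $k\ge1$ times. The only term that loses a derivative is $2\varepsilon m_1\partial^{k+1}q$, and it is handled by integration by parts. Moser's inequalities give
$$\tfrac d{dt}\|q\|_{H^k}^2\le C(\|q\|_{H^{k-1}})(1+\|q\|_\infty^2)\|q\|_{H^k}^2.$$
By induction and (i), smooth solutions are global.

**Step 3: differences.** Let $m,\tilde m$ be solutions that are locally bounded in $\mathcal E$ and have derivatives in $L^4_{\rm loc}L^\infty$. For $h=m-\tilde m$,
$$\tfrac12\tfrac d{dt}\|h\|^2=\int\tilde m'\cdot(h\times m')-\varepsilon m_1'|h|^2+2\varepsilon h_1\,h\cdot\tilde m'\,dx+O(\|h\|^2).$$
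The components of $h,m',\tilde m'$ along $m$ are $\frac12|h|^2$, $0$ and $h\cdot\tilde m'$. So the triple product is at most $\frac32|h|^2|m'||\tilde m'|$ in absolute value, and
$$\big|\tfrac d{dt}\|h\|^2\big|\lesssim(1+\|m'\|_\infty^2+\|\tilde m'\|_\infty^2)\|h\|^2.\tag{4}$$
This proves uniqueness in that class.

**Step 4: the limit.** Let smooth data $m^j(0)$ converge to $m(0)$ in $\mathcal E$. By Steps 1–3, on bounded intervals $m^j-Q_0$ is Cauchy in $C_tL^2$ and bounded in $H^1$. The limit $m$ is a solution obeying the same bounds.

All terms of $E$ except $\frac12\|m'\|^2$ pass to the limit, so $E(m(t))\le E(m(0))$. Restarting at time $t$ and using uniqueness gives equality. Hence $\|(m^j)'(t_j)\|\to\|m'(t)\|$ whenever $t_j\to t$, and the convergence holds in $C_t\mathcal E$. The same argument, applied to arbitrary convergent data, gives continuous dependence. ∎

## 3. Frames, momentum and orbital stability

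For $w:\mathbb R\to\mathbb S^2$ near $e_3$, write $u=(w_1,w_2)$ for its horizontal part. We identify horizontal vectors with $\mathbb R^2$ and set $\sigma(u,v)=\int u_1v_2-u_2v_1$.

Given $R:\mathbb R\to SO(3)$, define $\Omega$ by $R^{-1}R'=\Omega\times{}$, and let $E_j=R^{-1}e_j$. Using $(Rw)'=R(w'+\Omega\times w)$, we find
$$R^{-1}N(Rw)=w\times w''+\beta(w)w'+Z(w),\tag{5}$$
where
$$\begin{aligned}\beta(w)&=2(\varepsilon E_1-\Omega)\cdot w,\\ Z(w)&=\Omega'-(\Omega'\cdot w)w+\big((2\varepsilon E_1-\Omega)\cdot w\big)\Omega\times w+(E_3\cdot w)\,w\times E_3.\end{aligned}$$

**Lemma 1.** *For any $c\in\mathbb R$ and vector function $\Xi(x)$, the linearization at $u=0$ of the horizontal part of $w\times w''+(c+\beta(w))w'+Z(w)+\Xi\times w$ is skew for $\sigma$.*

*Proof.* The linearization has the form $e_3\times u''+(c+\beta(e_3))u'+B(x)u$. It is skew if $\operatorname{tr}B=\partial\beta(e_3)$. The trace is the divergence on $\mathbb S^2$ of $Z(w)+\Xi\times w$ at $e_3$. Rotation fields are divergence free, so this divergence equals $-2\Omega'\cdot w+2\varepsilon E_1\cdot(\Omega\times w)$. This is the $x$-derivative of $\beta$ at fixed $w$, because $E_1'=-\Omega\times E_1$. ∎

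Let $R_0$ have columns $e_1$, $(0,p,-b)$ and $Q_0$. Then $\Omega=be_1$, $E_1=e_1$ and $E_3=(0,-b,p)$. Up to cubic terms, the horizontal part of (5) is $\mathcal Au+\mathcal B(u)$, where
$$\mathcal Au=(L_0u_2,-L_\varepsilon u_1),\qquad\mathcal B(u)=2(\varepsilon-b)u_1u'+2bp\,u_2\,(-u_2,u_1).\tag{6}$$

For $\|m_1\|_\infty<1$, we use the translation-invariant momentum of [KMV],
$$P(m)=-\int\frac{m_1(m_2m_3'-m_3m_2')}{1-m_1^2}.$$
This is the integral along $m$ of a primitive of the area form on $\mathbb S^2\setminus\{\pm e_1\}$. Therefore
$$dP(m)[h]=\int m\cdot(h\times m'),\qquad dP(m)[N(m)]=-\tfrac12\int(|m'|^2+m_3^2)'=0.\tag{7}$$

**Proof of Theorem 2.** We use the energy–momentum method [GSS]. By Theorem 3 we may assume that $m$ is smooth.

If $d(m)$ is small, the implicit function theorem gives $y$ such that $m(\cdot+y)=R_0w$, $\langle u_2,b\rangle=0$ and $\|u\|_{H^1}\simeq d(m)$. Expanding,
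$$\begin{aligned}E(m)-E(Q_0)&=\tfrac12\langle L_\varepsilon u_1,u_1\rangle+\tfrac12\langle L_0u_2,u_2\rangle+O(\|u\|_{H^1}^3),\\ P(m)&=-\langle u_1,b\rangle+O(\|u\|_{H^1}^2).\end{aligned}$$
For small $s>0$ we have $L_\varepsilon\ge sL_0+(1-s)L_{\varepsilon_*}$. So $L_\varepsilon$, like $L_0$, is $H^1$-coercive on $b^\perp$. For large $C$ it follows that
$$E(m)-E(Q_0)+CP(m)^2\simeq d(m)^2.$$
The left side is conserved while $d(m)$ is small, and a continuity argument finishes the proof. ∎

## 4. The linearized operator

From now on $\varepsilon\ge-\frac14$ and $\varepsilon\ne0$.

The operator $L_\varepsilon$ is invertible. For $\varepsilon>0$ it is positive. For $\varepsilon<0$ we have $\langle L_\varepsilon b,b\rangle<0$ and $L_\varepsilon\ge\frac12$ on $b^\perp$, so the min-max principle applies. The function $\Lambda=L_\varepsilon^{-1}b$ is even. Moreover $M=\langle\Lambda,b\rangle=\langle L_\varepsilon\Lambda,\Lambda\rangle$ is nonzero, because $L_\varepsilon$ is positive on $b^\perp$.

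Let $F=\partial+p$ and $F^*=-\partial+p$. Then $F(bh)=bh'$, $F^*F=L_0$ and $FF^*=1-\partial^2$. Hence
$$K:=FL_\varepsilon F^*=(1-\partial^2)^2+2\varepsilon V,\qquad Vr=-(br')'+b^3r.$$
The quadratic form of $K-1$ is
$$\mathcal K(r)=\int r''^2+2r'^2+2\varepsilon(br'^2+b^3r^2).$$

### 4.1. The internal mode

**Lemma 2.** *For $-\frac14\le\varepsilon<0$, the spectrum of $K$ below $1$ is one simple eigenvalue $\lambda^2$, with $\frac12<\lambda<1$ and $1-\lambda\simeq\varepsilon^2$. It has an even eigenfunction $\phi$ with $\phi(0)=1$, and*
$$\|\phi\|_\infty+\|\phi'\|_{L^1}\lesssim1,\qquad\|\phi''\|_{W^{2,1}}\lesssim|\varepsilon|.\tag{8}$$

*Proof.* The essential spectrum is $[1,\infty)$, and
$$\mathcal K(r)\ge\|r''\|^2+\tfrac32\|r'\|^2-2|\varepsilon|\int b^3r^2.\tag{9}$$
By (2), $\mathcal K(r)\ge0$ when $r(0)=0$. So there is at most one eigenvalue below $1$, counted with multiplicity. Its eigenfunction cannot vanish at $0$, and is therefore even.

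Test with $r=\chi(s|\varepsilon|x)$, where $\chi$ is a fixed bump equal to $1$ on $[-1,1]$ and $s$ is a small constant. This shows that the eigenvalue exists and that $1-\lambda^2\gtrsim\varepsilon^2$. Since $\int b^3r^2\le\frac\pi2\|r\|\|r'\|$, (9) also gives $1-\lambda^2\le\pi^2\varepsilon^2/4$.

With $\kappa=\sqrt{1-\lambda}\simeq|\varepsilon|$, the eigenvalue equation becomes
$$\phi=\frac{e^{-\kappa|\cdot|}}{2\kappa}*h,\qquad h=-2\varepsilon(1+\lambda-\partial^2)^{-1}V\phi.\tag{10}$$
From $\mathcal K(\phi)<0$, (2) and (9) we get $\|\phi'\|_{H^1}\lesssim1$. Hence $\|V\phi\|_{L^1}\lesssim1$ and $\|h\|_{W^{2,1}}\lesssim|\varepsilon|$. Now (8) follows from (10) and $\phi''=\kappa^2\phi-h$. ∎

By (10), $\phi$ and its derivatives decay like $e^{-\kappa|x|}$. Define the odd functions $Y_1=F^*\phi$ and $Y_2=\lambda^{-1}L_\varepsilon Y_1$. Then $FY_2=\lambda\phi$ and $L_0Y_2=\lambda Y_1$. Thus $Y=(Y_1,-iY_2)$ satisfies $\mathcal AY=-i\lambda Y$. This eigenspace is one-dimensional, because $\mathcal Av=-i\lambda v$ implies $KFv_2=\lambda^2Fv_2$, and $Fv_2$ determines $v$.

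**Convention.** When $\varepsilon>0$, every object associated with the internal mode is omitted. This applies to $\phi$ and $Y$, and below to $z$, $H$ and the indices $j=2,3$.

Set
$$\xi^0_0=(0,-b),\quad\xi^0_1=(-\Lambda,0),\quad\xi^0_2=(Y_1,0),\quad\xi^0_3=(0,Y_2).$$
Their span is $\mathcal A$-invariant, with eigenvalues $0,\pm i\lambda$. The matrix $\sigma(\xi_j^0,\xi_k^0)$ is block diagonal by parity. It is invertible, since $\sigma(\xi_1^0,\xi_0^0)=M$ and $\sigma(\xi_2^0,\xi_3^0)=\lambda\|\phi\|^2$.

Let $\rho=\operatorname{sech}(x/2)$ if $\varepsilon>0$, and $\rho=\operatorname{sech}(\kappa x/2)$ if $\varepsilon<0$. Put $\|f\|_\rho^2=\int\rho|f|^2$. Then $b\le\rho$, and $\phi,\xi_j^0\in\rho H^k$ for all $k$.

### 4.2. The Fermi golden rule

**Lemma 3.** *There is a finite set $\Sigma\subset[-\frac14,0)$ with the following property. For $\varepsilon\in[-\frac14,0)\setminus\Sigma$ there are real functions $g_1,g_2$, bounded together with their derivatives, such that $L_\varepsilon g_1=2\lambda g_2$, $L_0g_2=2\lambda g_1$, and*
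$$\Gamma:=\int\big[(\varepsilon-b)Y_1Y_1'+bpY_2^2\big]g_2+\big[(\varepsilon-b)Y_1Y_2'+bpY_1Y_2\big]g_1\ne0.$$

*Proof.* **Step 1: construction.** Let $k=\sqrt{2\lambda-1}$ and $l=\sqrt{2\lambda+1}$. A fundamental solution of $(1-\partial^2)^2-4\lambda^2$ is
$$\Psi(x)=-\frac1{8\lambda}\Big(\frac{\sin k|x|}{k}+\frac{e^{-l|x|}}{l}\Big)\in W^{3,\infty}.$$
Suppose that $h\in L^2(\cosh x\,dx)$ solves
$$h+2\varepsilon V(\Psi*h)=V\cos kx.\tag{11}$$
Then $s=\cos kx-2\varepsilon\Psi*h$ satisfies $Vs=h$, hence $Ks=4\lambda^2s$, and it has bounded derivatives of all orders. We take $g_1=F^*s$ and $g_2=(2\lambda)^{-1}L_\varepsilon g_1$.

By analytic perturbation theory, $\lambda$ and $\phi\in H^4$ extend holomorphically to a connected complex neighbourhood of $[-\frac14,0)$ on which $|\operatorname{Im}k|<\frac14$. There $h\mapsto V(\Psi*h)$ is a holomorphic Hilbert–Schmidt family on $L^2(\cosh x\,dx)$, because $V$ has coefficients $O(b)$. For small real $\varepsilon$, the operator on the left of (11) is invertible by a Neumann series. By the analytic Fredholm theorem, its inverse is meromorphic in $\varepsilon$.

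Near each real $\varepsilon$, formula (10) gives uniform exponential decay of $\phi$ at a rate exceeding $|\operatorname{Im}k|$. So $\Gamma$ is meromorphic near every point of $[-\frac14,0)$. We shall prove
$$\Gamma=\frac{3\pi}{2\sinh(\pi/2)}\,\varepsilon+O(\varepsilon^2)\qquad(\varepsilon\to0^-).\tag{12}$$
It follows that the zeros of $\Gamma$ and the poles of the inverse have no accumulation point in $[-\frac14,0]$. They form the finite set $\Sigma$.

**Step 2: splitting $\Gamma$.** We use (8), the identity $L_\varepsilon F^*=F^*(1-\partial^2)+2\varepsilon bF^*$, and $k=1+O(\varepsilon^2)$. For $j=1,2$ they give
$$Y_j=p\phi+d_j,\qquad\|d_j\|_\infty+\|d_j'\|_{L^1}+\|g_j-F^*\cos kx\|_\infty\lesssim|\varepsilon|,\qquad|\phi-1|\lesssim|\varepsilon x|.\tag{13}$$
Put $g=F^*\cos x=\sin x+p\cos x$, $Y_\pm=\frac12(Y_1\pm Y_2)$ and $g_\pm=\frac12(g_1\pm g_2)$. Regrouping gives $\Gamma=\varepsilon\Gamma_1+2\Gamma_2$, where
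$$\begin{aligned}\Gamma_1&=\int Y_1(Y_1'g_2+Y_2'g_1),\\ \Gamma_2&=\int bg_+(Y_+F^*Y_+-Y_-FY_+)+bg_-(Y_1Y_-'+pY_2Y_-).\end{aligned}$$

By (8) and (13), $\Gamma_1=\int(p^2\phi^2)'F^*\cos kx+O(\varepsilon)$. The function $p^2F^*\cos kx$ has a uniformly bounded primitive, and $\|(\phi^2)''\|_{L^1}\lesssim|\varepsilon|$. So the term in which the derivative falls on $\phi^2$ is $O(\varepsilon)$, and
$$\Gamma_1=2\int b^2pg+O(\varepsilon).$$

**Step 3: the term $\Gamma_2$.** Write $Y_+=p+\eta$. Since $Fp=1$, (13) gives
$$\Gamma_2=\int g_+\,bpF^*p+\int\eta\,\big(bgF^*p+F(bpg)\big)-\int Y_-\,bg+O(\varepsilon^2).$$
From $L_0(bh)=b(2ph'-h'')$, $F^*p=1-2b^2$ and $Fg=2\cos x$, we get
$$\begin{aligned}bpF^*p&=-\tfrac12(L_0-2)(bp),\\ bgF^*p+F(bpg)&=2bp\cos x=(L_0-1)(b\sin x),\\ bg&=\tfrac12(L_0+1)(b\sin x).\end{aligned}$$
The eigenvalue equations read $(L_0\mp\lambda)Y_\pm=-\varepsilon bY_1$ and $(L_0-2\lambda)g_+=-\varepsilon bg_1$. Also $L_0p=p$ and $\lambda=1+O(\varepsilon^2)$. Moving $L_0$ across in each of the three integrals gives
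$$\Gamma_2=\frac\varepsilon2\int b^2pg-\varepsilon\int b^2p\sin x+\frac\varepsilon2\int b^2p\sin x+O(\varepsilon^2)=\frac\varepsilon2\int b^2p^2\cos x+O(\varepsilon^2).$$
Hence
$$\Gamma=\varepsilon\int b^2(2p\sin x+3p^2\cos x)+O(\varepsilon^2).$$
Let $I_0=\int b^2\cos x=\pi/\sinh(\pi/2)$. The identities $(b^2)'=-2b^2p$ and $(b^2)''=6b^2p^2-2b^2$ give $\int b^2p\sin x=I_0/2$ and $\int b^2p^2\cos x=I_0/6$. This proves (12). ∎

### 4.3. A positive commutator

For $B\ge1$ put
$$\Phi=B\arctan(x/B),\qquad\omega=\Phi'=(1+x^2/B^2)^{-1},\qquad S=2\Phi\partial+\omega.$$
The operator $S$ is skew-symmetric.

**Lemma 4.** *There are $B$ and $C_0$ such that, for all real $r\in H^3$,*
$$\langle Kr,Sr\rangle+C_0\langle r,\phi\rangle^2\gtrsim r(0)^2+\int\omega(r'^2+r''^2).$$

*Proof.* Integration by parts gives
$$\begin{aligned}\langle Kr,Sr\rangle={}&\int4\omega(r''^2+r'^2)-3\omega''r'^2+(\tfrac12\omega^{(4)}-\omega'')r^2\\&+2\varepsilon\int(2b\omega+bp\Phi)r'^2+\big(3b^3p\Phi-\tfrac12(b\omega')'\big)r^2.\end{aligned}\tag{14}$$

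**Step 1: the limit $B=\infty$.** Let $\mathcal H=\{r:r'\in H^1\}$, with $\|r\|_{\mathcal H}^2=r(0)^2+\|r'\|_{H^1}^2$. Its elements satisfy $r^2=o(|x|)$ at infinity, so $C_c^\infty$ is dense in $\mathcal H$. Define
$$\mathcal V(r)=\int4r''^2+4r'^2+2\varepsilon\big[(2b+xbp)r'^2+3xpb^3r^2\big].$$
We claim that, for some $C_0$,
$$\mathcal V(r)+C_0\langle r,\phi\rangle^2\gtrsim\|r\|_{\mathcal H}^2.\tag{15}$$
For $\varepsilon>0$ this is clear, since every term is nonnegative.

Let $\varepsilon<0$. Since $(3xp-1)b^3=-(xb^3)'$,
$$\int(3xp-\tfrac32)b^3r^2=\int b^3(2xrr'-\tfrac12r^2)\le2\int x^2b^3r'^2.$$
Therefore
$$\mathcal V(r)-\tfrac32\mathcal K(r)\ge\int\tfrac52r''^2+\Big(1-2|\varepsilon|\big(\tfrac12b+xbp+2x^2b^3\big)\Big)r'^2.$$
We have $\cosh x\ge1+x^2/2\ge\sqrt2|x|$ and $b^2+p^2=1$. So
$$\tfrac12b+xbp+2x^2b^3\le\tfrac32b+\tfrac{|p|}{\sqrt2}\le\tfrac{\sqrt{11}}2<\tfrac53.$$
Since $|\varepsilon|\le\frac14$, this gives $\mathcal V(r)\ge\frac32\mathcal K(r)+\frac16\|r'\|_{H^1}^2$. Lemma 2 and density give $\mathcal K(r)\ge-C\langle r,\phi\rangle^2$. Finally, $2|\varepsilon|\int b^3r^2\le2\|r'\|_{H^1}^2-\mathcal K(r)$. These three inequalities prove (15).

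**Step 2: large $B$.** For $h\in\mathcal H$ with $h(0)=0$ we have the Hardy inequality
$$\int\omega h'^2-\frac2{B^2}\int\omega^2h^2=\int\omega\Big(h'-\frac hx\Big)^2\ge0.\tag{16}$$

Suppose that the lemma fails for this $C_0$. Then for each $B=n$ there is $r_n$ for which the right side of the asserted inequality equals $1$ and the left side is at most $1/n$. Since $\omega_n\ge\langle x\rangle^{-2}$, we have $|r_n|\lesssim\langle x\rangle^{3/2}$.

Along a subsequence, $r_n\to r\in\mathcal H$ in $C^1_{\rm loc}$, and $\sqrt{\omega_n}\,r_n^{(j)}\rightharpoonup r^{(j)}$ in $L^2$ for $j=1,2$. We may assume that the limits $a_j=\lim\int\omega_n|(r_n-r)^{(j)}|^2$ exist. Then
$$\int\omega_n|r_n^{(j)}|^2\to\|r^{(j)}\|^2+a_j,\qquad\|r\|_{\mathcal H}^2+a_1+a_2=1.$$
The second line of (14) and $\langle r_n,\phi\rangle$ pass to the limit, thanks to their exponentially decaying weights.

Since $r^2=o(|x|)$, we have $n^{-2}\int\omega_n^2(1+r^2)\to0$. Applying (16) to $r_n-r$ minus its value at $0$ gives
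$$\limsup\ n^{-2}\int\omega_n^2r_n^2\le a_1/2.$$
Now $\omega''\le6B^{-2}\omega^2$, $|\omega''|\lesssim B^{-2}\omega$ and $|\omega^{(4)}|\lesssim B^{-4}\omega^2$. So (14) yields
$$0\ge\mathcal V(r)+C_0\langle r,\phi\rangle^2+(4-3)a_1+4a_2.$$
By (15), $r=0$ and $a_1=a_2=0$, a contradiction. ∎

**Lemma 5.** *There is a bounded quadratic form $J$ on $H^1(\mathbb R;\mathbb R^2)$ such that, if $v\in C^1_tH^1$ and $v_t=\mathcal Av+G$, then*
$$\frac d{dt}J(v)\ge\|v\|_\rho^2-C\Big(\|G\|_{H^{-1}}+\sum_j|\sigma(v,\xi_j^0)|\Big)\|v\|_*,\qquad\|v\|_*:=\|v'\|+|v(0)|.$$

*Proof.* Write $\mathfrak e=\sum_j|\sigma(v,\xi_j^0)|$. Since $|v(x)|\lesssim\langle x\rangle^{1/2}\|v\|_*$, we have $\mathfrak e\lesssim\|v\|_*$. For small $\nu>0$, let $T=(1+\nu\partial)^{-1}$, which is convolution with $\nu^{-1}e^{-x/\nu}\mathbf 1_{x>0}$. Set
$$r=T(1-\partial^2)^{-1}Fv_1,\qquad q=TFv_2,\qquad[r]^2=\|r\|_\rho^2+\|r'\|_\rho^2+\|r''\|_\rho^2.$$

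**Recovering $v$.** Since $\ker F=\mathbb Rb$, there is a number $a$ such that
$$v_1=F^*(r+\nu r')+\tfrac12\langle v_1,b\rangle b,\qquad v_2=\nu q+ab+b\int_0^x\frac{(1-\nu p)q}{b}.$$
For $s$ between $0$ and $x$ we have $b(x)/b(s)\le2e^{-|x-s|}$ and $\rho(x)\le\rho(s)$. So the last term is $O(\|q\|_\rho)$ in the norm $\|\cdot\|_\rho$. Pairing $v_2$ with $\Lambda$ bounds $a$, since $M\ne0$. Pairing $v_1$ with $Y_2$ gives $\langle v_1,Y_2\rangle=\lambda\langle r+\nu r',\phi\rangle$. Thus, uniformly in $\nu$,
$$\|v\|_\rho\lesssim[r]+\|q\|_\rho+\mathfrak e,\qquad|\langle r,\phi\rangle|\lesssim\mathfrak e+\nu[r].\tag{17}$$

**The transformed system.** With $\tilde K=TKT^{-1}$, we have $r_t=q+h_1$ and $q_t=-\tilde Kr+h_2$, where
$$h_1=T(1-\partial^2)^{-1}FG_1,\qquad h_2=TF\big(G_2-\tfrac12\langle v_1,b\rangle L_\varepsilon b\big).$$
These satisfy $\|h_1\|+\|h_2\|_{H^{-1}}\le C_\nu(\|G\|_{H^{-1}}+\mathfrak e)$.

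We have $\tilde K-K=-2\varepsilon\nu\,T[\partial,V]$. The commutator $[\partial,V]$ has order two and coefficients $O(\rho)$, and $T$ is bounded on $L^2(\rho^{-1}dx)$ uniformly in $\nu$. Hence
$$|\langle(\tilde K-K)r,h\rangle|\lesssim\nu[r]\,\|h\|_\rho.\tag{18}$$

**The functional.** Let $J=\langle q,(\tau\rho-S)r\rangle$, with $S$ from Lemma 4 and $\tau>0$. Then
$$\dot J=\langle\tilde Kr,(S-\tau\rho)r\rangle+\tau\|q\|_\rho^2+\langle h_2,(\tau\rho-S)r\rangle+\langle(\tau\rho+S)q,h_1\rangle.$$
The right side of Lemma 4 dominates $[r]^2$. Also $|\langle Kr,\rho r\rangle|\lesssim[r]^2$ and $\|Sr\|_\rho\lesssim[r]$. By (17) and (18), we can fix $\tau$ and $\nu$ so small that the first term is at least $C^{-1}[r]^2-C\mathfrak e^2$.

Finally, $(Fv_j)'=Fv_j'+b^2v_j$, so $\|(Fv_j)'\|_{H^{-1}}+\|\langle x\rangle^{-2}Fv_j\|\lesssim\|v\|_*$. It follows that
$$\|r'\|_{H^1}+\|q'\|+\|\langle x\rangle^{-2}r\|+\|\langle x\rangle^{-2}q\|\lesssim\|v\|_*.$$
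Since $\Phi$ is bounded and $\omega+\rho\lesssim\langle x\rangle^{-2}$, the last two terms of $\dot J$ are $O\big((\|G\|_{H^{-1}}+\mathfrak e)\|v\|_*\big)$. Use (17) and multiply $J$ by a large constant. ∎

## 5. Profiles and modulation

For a horizontal vector $U$, let $\operatorname{Rot}(U)=\exp\big((e_3\times U)\times\big)$. Then
$$\operatorname{Rot}(U)e_3=\frac{\sin|U|}{|U|}U+\cos|U|\,e_3.$$

**Travelling walls.** Take $Q=R_0\operatorname{Rot}(U)e_3$, with $U\in\rho H^{10}$, $U_1$ even and $U_2$ odd. Let $\mathcal F(U,c)$ be the horizontal part of $R_0^{-1}(N(Q)+cQ')$. By (5), $\mathcal F$ is a smooth map into the pairs in $\rho H^8$ with odd first component and even second component.

Its $U$-derivative at $(0,0)$ is $\mathcal A$. On these spaces $\mathcal A$ is injective, and it is a compact perturbation of an invertible constant-coefficient operator. So it is an isomorphism. The implicit function theorem gives a smooth curve of zeros $U_c$, with $\partial_cU_c|_{c=0}=\xi_1^0$.

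Set $R_c=R_0\operatorname{Rot}(U_c)$ and $Q_c=R_ce_3$. Since $N(Q_c)+cQ_c'$ is tangent to the sphere, its remaining component vanishes too. Thus $Q_c(x-ct)$ solves (1).

**Their internal mode.** Let $\mathcal A_c$ be the linearization of $R_c^{-1}\big(N(R_cw)+c(R_cw)'\big)$ at $e_3$. The operator $\mathcal A+i\lambda:\rho H^{10}\to\rho H^8$ is Fredholm of index zero, because the inverse of its constant-coefficient part has kernel $O(e^{-\kappa|x|})$. Its null space is $\mathbb CY$. Its range is $\sigma$-orthogonal to $\bar Y$, while $\sigma(Y,\bar Y)=2i\lambda\|\phi\|^2\ne0$.

The eigenvalue is therefore algebraically simple. It continues smoothly in $c$ to a solution of $\mathcal A_cY^c=-i\lambda_cY^c$. By Lemma 1, $(\lambda_c-\bar\lambda_c)\sigma(Y^c,\overline{Y^c})=0$, so $\lambda_c$ is real.

**The profile.** For small $\theta=(c,z)\in\mathbb R\times\mathbb C$, with coordinates $(\theta_1,\theta_2,\theta_3)=(c,\operatorname{Re}z,\operatorname{Im}z)$, set
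$$R_\theta=R_c\operatorname{Rot}\big(\operatorname{Re}(zY^c)\big),\qquad Q_\theta=R_\theta e_3,\qquad X(\theta)=(0,-i\lambda_cz).$$
Define $\Omega_j$ by $R_\theta^{-1}R_\theta'=\Omega_0\times{}$ and $R_\theta^{-1}\partial_{\theta_j}R_\theta=\Omega_j\times{}$. Let $\xi_j=\Omega_j\times e_3$. These are smooth functions of $\theta$ with values in $\rho H^8$, and $\xi_j=\xi_j^0$ at $\theta=0$.

The residual
$$\mathcal R_\theta=R_\theta^{-1}\big(N(Q_\theta)+cQ_\theta'-X\cdot\partial_\theta Q_\theta\big)$$
is horizontal. By construction, it vanishes together with its $z$-derivatives at $z=0$. By (6) and Taylor's formula,
$$\mathcal R_\theta=\mathcal B\big(\operatorname{Re}(zY)\big)+O(|\theta||z|^2)\quad\text{in }\rho H^8.\tag{19}$$

**Modulation.** Let $m$ be as in Theorem 1. The matrix $\sigma(\xi_j^0,\xi_k^0)$ is invertible, so Theorem 2 and the implicit function theorem give, for all $t$,
$$m(t,x+y(t))=R_{\theta(t)}w(t,x),\qquad\sigma(u,\xi_j)=0\ \text{ for all }j,\qquad|\theta|+\|u\|_{H^1}+|y(0)|\lesssim\delta.\tag{20}$$
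The parameters are $C^1$, because the orthogonality conditions are linear in $m$ and $m_t\in C_tH^{-1}$.

Put $\mu_0=\dot y-c$ and $\mu_j=X_j(\theta)-\dot\theta_j$ for $j\ge1$. Let $\beta$ and $Z$ be as in (5) with $R=R_\theta$, and set
$$Z_\theta(w)=Z(w)+\Big(c\Omega_0-\sum_{j\ge1}X_j\Omega_j\Big)\times w.$$
Then $Z_\theta(e_3)=\mathcal R_\theta$, and
$$w_t=w\times w''+(c+\beta(w))w'+Z_\theta(w)+\mu_0w'+\sum_{j\ge0}\mu_j\Omega_j\times w.\tag{21}$$
Denote the sum of the first three terms by $\mathcal G_\theta(w)$, and let $\mathcal A_\theta$ be the linearization of its horizontal part at $e_3$. By Lemma 1, $\mathcal A_\theta$ is $\sigma$-skew. Using $w\times w''=(w\times w')'$, we get
$$u_t=\mathcal R_\theta+\mathcal A_\theta u+\sum_j\mu_j\xi_j+n_1'+n_2,\tag{22}$$
where
$$|n_1|+|n_2|\lesssim(|u|+|\mu|)(|u|+|u'|),\qquad|(\mathcal A_\theta-\mathcal A)u|\lesssim\delta(|u|+|u'|).$$

Differentiating the orthogonality conditions gives
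$$0=\sigma(\mathcal R_\theta,\xi_k)+\sum_j\mu_j\sigma(\xi_j,\xi_k)+\sigma\big(u,\dot\theta\cdot\partial_\theta\xi_k-\mathcal A_\theta\xi_k\big)+\sigma(n_1'+n_2,\xi_k).\tag{23}$$
Here $\mathcal A_\theta\xi_k$ lies in the span of the $\xi_j$ up to $O(\delta\rho)$, and $|\dot\theta|\lesssim\delta+|\mu|$. Hence
$$|\mu|\lesssim|z|^2+\delta\|u\|_\rho.\tag{24}$$

## 6. The virial estimate at large scale

Let $A$ be large and assume $\delta\le A^{-3}$. Until $A$ is fixed, constants are independent of $A$. Define
$$\zeta=\operatorname{sech}(x/A),\qquad f=\zeta e^{-icx/2}(u_1+iu_2),\qquad\mathcal N^2=\|f'\|^2+|u(t,0)|^2,\qquad\mathcal D=\mathcal N+|z|^2.$$
Rescaling (2) gives
$$\frac1{2A^2}\int\zeta^2|f|^2\le(\log2)\|f'\|^2+\frac2A|u(t,0)|^2.\tag{25}$$
Also $\zeta|u'|\le|f'|+2A^{-1}|f|$ and $|f|\lesssim\langle x\rangle^{1/2}\mathcal N$. Together with (24), this yields
$$\|\zeta^2u'\|+A^{-1}\|\zeta^2u\|+\|\langle x\rangle^2u\|_\rho+\|\langle x\rangle^2u'\|_\rho\lesssim\mathcal N,\qquad|\mu|\lesssim\mathcal D.\tag{26}$$

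As in [KMM2], an integration by parts gives
$$\int\zeta^2|u|^3=-3A\int\sinh(x/A)\,|f|^2|f|'\le3A\|f'\|\,\|u\|_\infty^{1/2}\Big(\int\zeta^2|u|^3\Big)^{1/2}.$$
Combining this with the pointwise bound on $\zeta|u'|$, we obtain
$$\int\zeta^2|u|\big(|u|^2+|u'|^2\big)\lesssim A^2\delta\,\mathcal N^2\le A^{-1}\mathcal N^2.\tag{27}$$

Let $\alpha(h)=(w_1h_2-w_2h_1)/(1+w_3)$. This is a primitive of the area form near $e_3$. Set
$$\varphi=A\tanh(x/A),\qquad\psi=\varphi-A\tanh x,\qquad I=\int\varphi\,\alpha(w')-\frac c2\int\psi\,(1-w_3).$$
The weights satisfy
$$\varphi'=\zeta^2,\qquad\psi'=\zeta^2-Ab^2,\qquad|\psi|\le A\zeta^2.$$
The decay of $\psi$ is the key point. The mass density $1-w_3$ has a cubic source term that is not localized, and (27) controls it only against a weight bounded by a multiple of $\zeta^2$.

**Lemma 6.** *For smooth solutions,*
$$\dot I\ge\tfrac14\mathcal N^2-C(\|u\|_\rho+|z|^2)\mathcal N-CA^{-1}\mathcal D^2.\tag{28}$$

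*Proof.* The field $Z_\theta(w)-w_3\,w\times e_3$ is a polynomial in $w$ with coefficients $O(\rho)$, and it equals $\mathcal R_\theta$ at $e_3$. So (21) takes the form
$$w_t=w\times(w''+w_3e_3)+(c+a)w'+\tilde Z,$$
where $a$ is real, $\tilde Z\perp w$, and
$$|a|\lesssim|u|+|\mu|+\delta\rho,\qquad|\tilde Z|\lesssim\rho\,(|u|+|z|^2+|\mu|),\qquad|\tilde Z_3|\lesssim|u||\tilde Z|.$$

We use $w\cdot w''=-|w'|^2$ and the identities
$$\partial_t\alpha(w')-\partial_x\alpha(w_t)=w\cdot(w_t\times w'),$$
$$w\cdot\big((w\times h)\times w'\big)=-h\cdot w',\qquad\alpha(w\times h)=\frac{w_3\,w\cdot h-h_3}{1+w_3}.$$
With $\jmath=u_1u_2'-u_2u_1'$, they give
$$\begin{aligned}\frac d{dt}\int\varphi\,\alpha(w')={}&\int\zeta^2\Big[\frac{1+3w_3}{2(1+w_3)}|w'|^2+\frac{w_3'^2}{(1+w_3)^2}-\frac{(1-w_3)^2}2-\frac{(c+a)\jmath}{1+w_3}\Big]\\&+\int(\zeta^2)''\log\frac{1+w_3}2+\int\varphi\,w\cdot(\tilde Z\times w')-\int\zeta^2\alpha(\tilde Z).\end{aligned}$$
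The third component of the equation gives
$$\frac d{dt}\int\psi(1-w_3)=\int(\zeta^2-Ab^2)\big(\jmath-c(1-w_3)\big)-\int\psi\,(aw_3'+\tilde Z_3).$$

Since $1-w_3=\frac12|u|^2+O(|u|^4)$, the main part of $\dot I$ is
$$\int\zeta^2\Big(|u'|^2-c\jmath+\frac{c^2}4|u|^2\Big)-\frac14\int(\zeta^2)''|u|^2=\|f'\|^2-\frac1{2A^2}\int\zeta^2|f|^2.$$
We have $\log2<\frac34$ and $|u(t,0)|^2\lesssim\|u\|_\rho\mathcal N$. By (25), the main part is therefore at least $\frac14\mathcal N^2-C\|u\|_\rho\mathcal N$.

Using $|c\psi|\lesssim\zeta^2$, we bound the remaining terms as follows.

- The terms of degree at least three in $u$, with weight $O(\zeta^2)$, are $O(A^{-1}\mathcal N^2)$ by (27).
- The other terms containing $a$ are bounded by $C\int\zeta^2(|\mu|+\delta\rho)|u||u'|\lesssim|\mu|\,\|u\|\,\|\zeta^2u'\|+\delta\mathcal N^2\lesssim\delta\mathcal D^2$.
- The term with weight $cAb^2$ is $O(A\delta\mathcal N^2)$.
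- The term containing $\dot c=-\mu_1$ is bounded by $CA|\mu|\,\|u\|\,\|\zeta^2u\|\lesssim A^2\delta\mathcal D^2$.
- Since $|\varphi|\le|x|$, the terms containing $\tilde Z$ are bounded by $C\int(|x||u'|+|u|)|\tilde Z|$. By (24) and (26), this is $O\big((\|u\|_\rho+|z|^2)\mathcal N\big)$.

This proves (28). ∎

## 7. Proof of Theorem 1

In Steps 1–3 we assume that $m$ is smooth.

**Step 1: the local estimate.** Let $v=\zeta^3u$. By (22),
$$v_t=\mathcal Av+G^0+\zeta G^1,\qquad G^0=\mathcal B\big(\operatorname{Re}(zY)\big)+\sum_j\mu_j\xi_j^0,$$
where
$$\zeta G^1=\Big[\zeta^3\Big(\mathcal R_\theta+\sum_j\mu_j\xi_j\Big)-G^0\Big]+[\zeta^3,\mathcal A]u+\zeta^3\big((\mathcal A_\theta-\mathcal A)u+n_1'+n_2\big).$$
By (19), the first term is pointwise $O(A^{-2}\langle x\rangle^2\rho\,\mathcal D)$. The second is pointwise $O(A^{-1}\zeta^3|u'|+A^{-2}\zeta^3|u|)$. The third, divided by $\zeta$, has $H^{-1}$ norm $O\big(\delta(\|\zeta^2u\|+\|\zeta^2u'\|)\big)$. So (24) and (26) give
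$$\|G^1\|_{H^{-1}}\lesssim A^{-1}\mathcal D,\qquad\|G^0\|\lesssim|z|^2+\delta\mathcal N.\tag{29}$$
By (20) and (26), we also have $\|v\|_*\lesssim\mathcal N$ and $|\sigma(v,\xi_j^0)|+\|u-v\|_\rho\lesssim A^{-2}\mathcal N$. Lemma 5 now yields
$$\dot J\ge\tfrac12\|u\|_\rho^2-C|z|^2\mathcal N-CA^{-1}\mathcal D^2.\tag{30}$$

**Step 2: the internal mode ($\varepsilon<0$).** With $g_1,g_2$ from Lemma 3, define
$$\ell(v)=\langle v_1,g_2\rangle+i\langle v_2,g_1\rangle.$$
Then $\ell(\mathcal Av)=-2i\lambda\ell(v)$. Since $\mathcal A+2i\lambda$ is invertible on the complex span of the $\xi_j^0$, it follows that $\ell(\xi_j^0)=0$.

Inserting $\operatorname{Re}(zY)=(Y_1\operatorname{Re}z,\,Y_2\operatorname{Im}z)$ in (6) gives
$$\ell(G^0)=\tfrac12\Gamma z^2+a_1\bar z^2+a_2|z|^2$$
with real constants $a_1,a_2$. By (26) and (29),
$$|\ell(v)|\lesssim A^{3/2}\mathcal N,\qquad|\ell(\zeta G^1)|\lesssim A^{1/2}\|G^1\|_{H^{-1}}\lesssim A^{-1/2}\mathcal D.$$
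Since $\dot z=-i\lambda z+O(|\mu|+\delta|z|)$, we have
$$\tfrac d{dt}\bar z^2=2i\lambda\bar z^2+O(\delta\mathcal D),\qquad\tfrac d{dt}|z|^2=O(\delta\mathcal D).$$
Hence the functional
$$H=\frac2\Gamma\operatorname{Re}\Big(\bar z^2\ell(v)-\frac{a_1\bar z^4}{4i\lambda}-\frac{a_2|z|^2\bar z^2}{2i\lambda}\Big)$$
satisfies
$$\dot H\ge|z|^4-CA^{-1/2}\mathcal D^2.\tag{31}$$

**Step 3: integrated decay.** By (28), (30), (31) and Young's inequality, we can choose $C_1$ and then $C_2$, both independent of $A$, so that
$$\frac d{dt}(I+C_1J+C_2H)\ge\tfrac18\mathcal N^2+|z|^4-CA^{-1/2}\mathcal D^2.$$
Fix $A\ge2/\gamma$ so large that the right side is at least $\mathcal D^2/10$, and take $\delta_0\le A^{-3}$ small. The three functionals are $O(\delta^2)$ uniformly in time, so
$$\int_0^\infty\mathcal D^2\,dt\le C\delta^2.\tag{32}$$

By Theorem 3 and the continuity of the decomposition (20), estimate (32) extends to all the solutions in Theorem 1. The relations (22)–(24) and (26) hold for them directly. From here on, smoothness is not needed.

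We have $m(t,\cdot+y)-Q_c=R_\theta(w-e_3)+(Q_\theta-Q_c)$. So the norm in (b) is $O(\mathcal N+|z|)$. Since $\mathcal N\lesssim\delta$, (32) proves (b).

**Step 4: decay of $z$ and $u$.** By (32), the functions $|z|^4$ and $\|u\|_\rho^2$ are integrable in time. They are also Lipschitz, because $\dot z$ is bounded and $u_t$ is bounded in $H^{-1}$. So both tend to zero. As $u$ is bounded in $H^1$, it tends to zero weakly in $H^1$ and locally uniformly. By (24), $\dot y-c\to0$.

**Step 5: convergence of the speed.** By (7),
$$\partial_{\theta_j}P(Q_\theta)=\sigma(\xi_j,\xi_0),\qquad\sigma(\mathcal R_\theta,\xi_0)=-X\cdot\partial_\theta P(Q_\theta).$$
So, for $k=0$, the first two terms of (23) add up to $-\frac d{dt}P(Q_\theta)$.

To estimate the third term, let $w^h=R_\theta^{-1}Q_\theta(\cdot+h)$. By translation invariance of $N$,
$$\mathcal G_\theta(w^h)-X\cdot\partial_\theta w^h=R_\theta^{-1}\,(R_\theta\mathcal R_\theta)(\cdot+h).$$
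Differentiating at $h=0$ gives $\mathcal A_\theta\xi_0-X\cdot\partial_\theta\xi_0=O(|z|^2\rho)$. Thus (23) and (26) imply
$$\Big|\frac d{dt}P(Q_\theta)\Big|\lesssim(|z|^2+|\mu|+\mathcal N)\mathcal N\lesssim\mathcal D^2.$$
By (32), $P(Q_{\theta(t)})$ converges, with total variation $O(\delta^2)$.

The smooth function $P(Q_\theta)$ equals $Mc+O(|\theta|^2)$ with $M\ne0$, and $z\to0$. Hence $c(t)$ has a limit $c_+=c(0)+O(\delta^2)$. Together with Step 4, this proves (a).

Finally, at $t=0$ the decomposition (20) gives
$$m_1(\cdot+y)=-c\Lambda+Y_1\operatorname{Re}z+u_1+O(\delta^2),\qquad\langle u_1,b\rangle=O(\delta^2),\qquad y=O(\delta).$$
Pairing with $b$ yields $\int b\,m_1(0)=-Mc(0)+O(\delta^2)$. This proves (c). ∎

**The symmetric case.** Symmetry is preserved by the flow, by uniqueness. For symmetric $m$, the horizontal part of $R_0^{-1}m$ is odd, while $\xi_0^0$ and $\xi_1^0$ are even. For $\varepsilon>0$, local uniqueness in (20) therefore gives $y\equiv c\equiv0$, as stated in the introduction.
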